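\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xt}{\widetilde{\mathcal{X}}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\dell}{\delta_{\mathrm{ell}}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}

\title[The kernel of $\rho_5$ in genus three]{The kernel of the level $5$ $\mathrm{SO}(3)$-quantum representation in genus three}
\author{Claude}
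\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Masbaum asked whether the kernel of the $\mathrm{SO}(3)$-Witten-Reshetikhin-Turaev representation $\rho_p$ of the mapping class group of a closed surface of genus $g\geq 3$ is generated by $p$-th powers of Dehn twists. We prove that it is when $g=3$ and $p=5$, and deduce that the image is then a thin group. At level $5$ we obtain the same description of the kernel for surfaces of genus $g$ with $n$ marked points when $2g+n\leq 7$, apart from $(g,n)=(1,1),(2,0)$. In arbitrary genus, it holds for mapping classes supported on a connected subsurface of Euler characteristic at least $-5$. The proof studies the period map of the Hodge structure on the representation.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 3$ and let $p\geq 5$ be a prime. The $\mathrm{SO}(3)$-Witten-Reshetikhin-Turaev TQFT \cite{RT91,BHMV95} provides a projective representation
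$$\rho_p:\Mod(\Sigma)\longrightarrow \mathrm{PGL}_d(\Z[\zeta_p]),$$
where $\zeta_p$ is a primitive $p$-th root of unity; the integral structure is due to Gilmer and Masbaum \cite{GM07}. Its image is infinite \cite{F99,M99} and dense in a projective unitary group \cite{LW05}, and its reductions modulo maximal ideals prime to $p$ were recently determined \cite{DGS26}. The kernel is less well understood. It contains the subgroup $T_p$ generated by the $p$-th powers of Dehn twists, and Masbaum \cite{M08} asked whether it contains anything else. We use the formulation of \cite{DS23}.

\begin{question}\label{q:kernel}
For $g\geq 3$ and $p\geq 5$ prime, is $\Ker\rho_p=T_p$?
\end{question}

The best upper bounds so far are those of Detcherry and Santharoubane \cite{DS23}. Write $J_1$ for the Torelli group and $J_2$ for the Johnson subgroup. They show that $\Ker\rho_p\subset [J_1,J_1]T_p$, and that $\Ker \rho_p\subset [J_2,J_2]T_p$ if $g\geq 6$ and $p$ is large. These subgroups are the kernels of the reductions of $\rho_p$ modulo $1-\zeta_p$ and $(1-\zeta_p)^2$. They therefore have finite index in $\Mod(\Sigma)$, whereas $T_p$ has infinite index. To our knowledge, Question \ref{q:kernel} had not been answered for any pair $(g,p)$. We answer it for the first one.

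\begin{theorem}\label{thm:genus3}
Let $\Sigma$ be a closed surface of genus $3$. Then
$$\Ker\rho_5=T_5.$$
\end{theorem}

The proof also applies to surfaces with marked points. Let $\Mod_{g,n}$ be the pure mapping class group of a surface of genus $g$ with $n$ marked points. Let
$$\rho_{g,n}:\Mod_{g,n}\longrightarrow \mathrm{PGL}(V_{g,n})$$
be the level $5$ representation with all marked points colored by $2$, also called the Fibonacci representation. We call $(g,n)$ \emph{regular} if $3g-3+n\geq 1$ and $(g,n)\neq (1,1),(2,0)$. The general curve of a regular type has no non-trivial automorphism.

\begin{theorem}\label{thm:marked}
If $(g,n)$ is regular and $2g+n\leq 7$, then $\Ker\rho_{g,n}=T_5$.
\end{theorem}

The types $(0,4)$, $(0,5)$, $(1,2)$, $(1,3)$ and $(2,1)$ go back to Deroin and March\'e \cite{DM22}, whose work is the closest to ours. They show that in these five cases $\rho_{g,n}$ is the holonomy of a complex hyperbolic structure on a compactification of the moduli space. The new types are
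$$(0,6),\ (0,7),\ (1,4),\ (1,5),\ (2,2),\ (2,3),\ (3,0),\ (3,1).$$
For these, the symmetric space on which $\rho_{g,n}$ acts has larger dimension than the moduli space. In type $(3,0)$ the complex dimensions are $54$ and $6$.

We give two consequences. The first holds in every genus. A subsurface is called essential if none of its boundary components bounds a disk.

\begin{corollary}\label{cor:support}
Let $\Sigma$ be a closed surface of genus $g\geq 3$, and let $f\in\Mod(\Sigma)$ be supported on a connected essential subsurface of Euler characteristic at least $-5$. Then $f\in\Ker\rho_5$ if and only if $f\in T_5$.
\end{corollary}

\begin{corollary}\label{cor:thin}
Let $\Sigma$ be a closed surface of genus $3$. The group $\Mod(\Sigma)/T_5$ is linear, and is virtually the fundamental group of a closed aspherical complex manifold of complex dimension $6$. The image of $\rho_5$ is thin: it is a Zariski dense subgroup of infinite index in the arithmetic lattice of $\mathrm{PU}(9,6)$ defined by the integral TQFT.
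\end{corollary}

We do not use reductions of $\rho_5$. We start instead from Godfard's theorem \cite{God24} that $V_{g,n}$ carries a complex variation of Hodge structure. For a suitable root of unity, the first Hodge subspace is a line. It defines an equivariant holomorphic map
$$s:\Xt\longrightarrow \PP(V_{g,n}),$$
where $\Xt$ is the universal cover of a compact orbifold $\X$, the \emph{elliptic tail contraction} introduced in \cite{DM22}. Our main technical result has no restriction on the genus.

\begin{theorem}\label{thm:immersion}
For every regular $(g,n)$, the orbifold $\Xt$ is a manifold and $s$ is an immersion. More precisely, the differential of $s$ is at every point an isomorphism onto $\Hom(E_0,E_1)$, where $E_0$ and $E_1$ are the first two Hodge subspaces.
\end{theorem}

When $2g+n\leq 7$ there are at most three Hodge subspaces, and $E_1$ is a maximal negative subspace for the invariant Hermitian form. Then $s$ is a complete spacelike immersion of maximal dimension, and we show that this forces it to be injective. This last step is a complex version of an argument of Mess \cite{Mess07} for anti-de Sitter space, also used in pseudo-hyperbolic spaces in \cite{CTT19}.

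Question \ref{q:kernel} remains open for $p\geq 7$, and for $p=5$ and $g\geq 4$. Section \ref{sec:comments} explains where our argument stops.

\section{Preliminaries}
\label{sec:prelim}

From now on $p=5$ and $(g,n)$ is regular. We write $m=3g-3+n$, $V=V_{g,n}$ and $\rho=\rho_{g,n}$, and we work with complex coefficients.

\subsection{The representations at level $5$}
\label{sec:tqft}

We recall some facts from \cite{BHMV95}. The colors are $0$ and $2$. A pants decomposition $P$ has a connected trivalent dual graph $G$, with $m$ edges and with $n$ legs ending at the marked points. If an edge is a loop, the third edge at its vertex is called its \emph{stem}. A stem is never a leg, since $(g,n)\neq(1,1)$.

A coloring $c$ of the edges is \emph{admissible} if, after giving the legs the color $2$, every vertex has colors $(0,0,0)$, $(0,2,2)$ or $(2,2,2)$. The admissible colorings index a basis $(e_c)$ of $V$.

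More generally, a multicurve $\gamma$ gives a decomposition $V=\bigoplus_c V_c$ indexed by the colorings of $\gamma$. We call the $V_c$ \emph{blocks}. Each block is the tensor product of the spaces attached to the components of the complement of $\gamma$, and the mapping class groups of these components act factor by factor. The Dehn twist along a component of $\gamma$ has a linear lift which acts on $V_c$ by $1$ if that component has color $0$, and by $\mu$ if it has color $2$. Thus the non-zero blocks are the joint eigenspaces of these twists.

Here $\mu$ is a primitive fifth root of unity, determined by the embedding of $\Q(\zeta_5)$ in $\C$. All four values occur, and $\Ker\rho$ does not depend on the choice.

\begin{lemma}\label{lem:small}
Assume that $\mu=e^{\pm 2i\pi/5}$.
\begin{itemize}
\item[(i)] The space of a four-holed sphere has dimension at most $1$, unless all four boundary colors are $2$. In that case it has dimension $2$, and the representation is irreducible and preserves no definite Hermitian form.
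\item[(ii)] The space of a one-holed torus has dimension $1$ if the boundary color is $2$. If the color is $0$, it has dimension $2$, and the representation is irreducible with finite projective image.
\end{itemize}
\end{lemma}

\begin{proof}
The dimensions are found by counting colorings.

In genus $0$ the representation is linear. The three interior twists of a lantern relation have eigenvalues $1$ and $\mu$, and their product is the product of the four boundary twists, that is, $\mu^4$. Multiplying each by $\mu^2$ gives $A,B,C\in\mathrm{SL}_2(\C)$ with $ABC=1$, all of trace $\mu^2+\mu^{-2}=-\phi$, where $\phi=\frac{1+\sqrt5}{2}$. Hence
$$\mathrm{Tr}(ABA^{-1}B^{-1})=3\phi^2+\phi^3-2>2.$$
So $A$ and $B$ have no common eigenvector and do not lie in a conjugate of $\mathrm{SU}(2)$.

For the torus with boundary color $0$, the projective image is a non-trivial quotient of $\mathrm{PSL}_2(\Z)$ in which Dehn twists have order $5$. It is therefore a non-trivial quotient of the $(2,3,5)$ triangle group $A_5$, hence equal to $A_5$. This group is not solvable, so it fixes no point of $\PP^1$.
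\end{proof}

\subsection{Two compactifications of the moduli space}
\label{sec:orbifolds}

Let $\T$ be the Teichm\"uller space and $\M=\T/\Mod_{g,n}$ the moduli orbifold. Let $\Mb$ be its Deligne-Mumford compactification. A stable curve with $k$ nodes has a chart with coordinates $(t_1,\ldots,t_k,w)$, where $t_i$ smooths the $i$-th node. Setting $t_i=z_i^5$ defines the charts of a compact orbifold $\RR$, which has the same underlying space as $\Mb$ and has fundamental group $\Mod_{g,n}/T_5$; see \cite[Section 2]{DM22}.

These charts can be read in the augmented Teichm\"uller space $\Tb$ (see \cite{HK14} and \cite[Chapter XV]{ACG11}). It is the union of strata $\T_\gamma$, on which the multicurve $\gamma$ is pinched. A neighborhood of a point of $\T_\gamma$, divided by the fifth powers of the twists along $\gamma$, is a chart of $\RR$. In this chart the twist along the $i$-th curve multiplies $z_i$ by a number $\eta=e^{\pm2i\pi/5}$, whose sign depends only on orientation conventions. \emph{We fix the embedding of $\Q(\zeta_5)$ for which}
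$$\mu=\eta^{-1}.$$
For a pants decomposition $P$, the stratum $\T_P$ is a point, denoted by $x_P$.

An \emph{elliptic tail} is a subcurve of arithmetic genus $1$, without marked points, which meets the rest of the curve in a single node. Let $\Delta\subset\RR$ be the reduced divisor of curves with an elliptic tail. It is empty if $g=0$ and irreducible otherwise. The orbifold $\X$ in the next lemma is due to Deroin and March\'e \cite[Section 2]{DM22}. We include a construction by pseudostable curves.

\begin{lemma}\label{lem:contraction}
There is a compact complex orbifold $\X$ containing $\RR\setminus\Delta$ as the complement of an analytic subset of codimension at least $2$. Its generic isotropy group is trivial, and $\pi_1(\X)=\Mod_{g,n}/N$ for a normal subgroup $N\subset T_5$.
\end{lemma}

\begin{proof}
For regular $(g,n)$, pseudostable curves form a smooth proper Deligne-Mumford stack \cite{Sch91}, \cite[Section 1]{CTV18}. These curves have nodes and cusps as singularities, and those without cusps are exactly the stable curves without elliptic tails. The deformation space of such a curve has a coordinate $t$ for each node, a pair of coordinates $(u,v)$ for each cusp $y^2=x^3+ux+v$, and further coordinates $w$. The singular curves lie over the divisors $t=0$ and $4u^3+27v^2=0$. The cuspidal curves form a locus of codimension at least $2$.

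Let $f_{12},f_{20},f_{30}$ be Klein's icosahedral binary forms, scaled so that $4f_{20}^3+27f_{30}^2=f_{12}^5$. The map $q=(f_{20},f_{30}):\C^2\to\C^2$ is the quotient by the reflection group of order $600$ numbered $16$ in \cite{ST54}. It is unramified outside $4u^3+27v^2=0$, and has ramification index $5$ along the twelve lines $f_{12}=0$. We define the charts of $\X$ by setting $t=z^5$ for each node and $(u,v)=q(z',z'')$ for each cusp.

The germ of such a chart is a Galois cover of the deformation space, with ramification index $5$ along the divisor of singular curves. Since the chart is smooth, it is the cover defined by the normal subgroup of the local fundamental group generated by the fifth powers of the meridians. This description is intrinsic. Hence the automorphisms of the curve lift, and the charts are compatible. Away from the cuspidal curves they are the charts of $\RR\setminus\Delta$.

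Finally, $\M$ is the complement in $\X$ of a divisor whose meridians are fifth powers of Dehn twists. By van Kampen's theorem, $\pi_1(\X)$ is the quotient of $\Mod_{g,n}$ by the normal subgroup that they generate.
\end{proof}

\subsection{Hodge structures}
\label{sec:hodge}

The next statement is the case of the Fibonacci theory in the main theorem of \cite{God24}, pulled back to $\T$. It also follows from the rigidity theorem of \cite{God23} and Simpson's theorem \cite[Lemma 4.5]{Sim92}, as explained in the introduction of \cite{God24}.

\begin{theorem}[Godfard]\label{thm:godfard}
There are a Hermitian form $Q$ on $V$, with $\rho(\Mod_{g,n})\subset\mathrm{PU}(V,Q)$, and $Q$-orthogonal decompositions
$$V=\bigoplus_{k\in\Z}E_k(x),\qquad x\in\T,$$
depending smoothly and $\rho$-equivariantly on $x$, such that:
\begin{itemize}
\item[(i)] $(-1)^kQ$ is positive definite on $E_k(x)$;
\item[(ii)] $F_k=\bigoplus_{j\leq k}E_j$ is a holomorphic subbundle of $\T\times V$, and the derivatives of its local sections lie in $F_{k+1}$.
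\end{itemize}
\end{theorem}

The bundle $E_k\simeq F_k/F_{k-1}$ is holomorphic and carries the \emph{Hodge metric} $(-1)^kQ$. Differentiation induces holomorphic \emph{Kodaira-Spencer maps} from the tangent bundle to $\Hom(E_k,E_{k+1})$. We may shift the index $k$, provided that we change the sign of $Q$ when the shift is odd.

\begin{lemma}\label{lem:extension}
The decomposition extends equivariantly to the universal covers of $\RR$ and $\X$, and still satisfies (i) and (ii) there. In particular it extends continuously and equivariantly to $\Tb$.
\end{lemma}

\begin{proof}
We use Griffiths' removable singularity theorem \cite[Theorem 9.5]{Gr70}, \cite[Section 9]{GS69}: a horizontal holomorphic map from the complement of a normal crossing divisor in a polydisk to a period domain extends holomorphically to the polydisk. It applies to complex variations by passing to the real variation $V\oplus\overline V$. It also allows one to remove any nowhere dense closed analytic subset. Indeed, the smooth part of such a subset is locally contained in a smooth hypersurface, and one concludes by induction on the dimension.

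Let $U$ be a simply connected chart of $\RR$ or $\X$, and let $U^\circ$ be the part lying over $\M$. The group $\pi_1(U^\circ)$ is normally generated by meridians, and these map into $T_5\subset\Ker\rho$. The period map is thus single valued on $U^\circ$, and extends to $U$. The extensions are unique, so they glue and are equivariant.
\end{proof}

Scalars act trivially on $\Hom(E_j,E_k)$, so these are holomorphic orbifold vector bundles on $\RR$ and on $\X$.

\subsection{Spacelike immersions}
\label{sec:spacelike}

In this subsection $Q$ is any Hermitian form of signature $(r,m)$ on a vector space $V$, with $r\geq1$, and we write $Q(v)=Q(v,v)$. The tangent space of $\PP(V)$ at a positive line $L$ is $\Hom(L,L^\perp)$. We give it the indefinite form $\alpha\mapsto -Q(\alpha(v))$, where $v\in L$ and $Q(v)=1$.

\begin{proposition}\label{prop:spacelike}
Let $Y$ be a connected complex manifold of dimension $m$, and let $s:Y\to\PP(V)$ be a holomorphic map whose values are positive lines. Assume that the above form pulls back to a positive definite and complete metric on $Y$. Then $s$ is injective and $Y$ is contractible.
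\end{proposition}

\begin{proof}
Let $\mathcal S$ be the space of $r$-dimensional positive definite subspaces $W\subset V$. It is the symmetric space of $\mathrm{PU}(r,m)$, and is contractible of complex dimension $rm$. Its tangent space at $W$ is $\Hom(W,W^\perp)$. The Hilbert-Schmidt norm with respect to $Q|_W$ and $-Q|_{W^\perp}$ is a complete metric on $\mathcal S$. Consider the closed submanifold
$$I=\{(y,W)\in Y\times\mathcal S\ |\ s(y)\subset W\}.$$
It is a fiber bundle over $Y$. The fiber over $y$ is the symmetric space of the form $Q|_{s(y)^\perp}$, of signature $(r-1,m)$. So $I$ is homotopy equivalent to $Y$, and has complex dimension $m+(r-1)m=\dim\mathcal S$.

Let $(\xi,A)$ be tangent to $I$ at $(y,W)$. Choose $v\in s(y)$ with $Q(v)=1$, and put $u=ds(\xi)(v)\in v^\perp$. Write $u=u'+u''$ with $u'\in W$ and $u''\in W^\perp$. Differentiating the condition $s(y)\subset W$ gives $u''=Av$. Therefore
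$$\|\xi\|^2=-Q(u)=-Q(u')-Q(u'')\leq -Q(Av)\leq\|A\|^2.$$
In particular $A=0$ implies $\xi=0$. By equality of dimensions, the projection $I\to\mathcal S$ is a local diffeomorphism.

The inequality also shows that the pull-back to $I$ of the metric of $\mathcal S$ is at least half the restriction of the product metric. It is therefore complete, and $I\to\mathcal S$ is a covering. Since $I$ is connected and $\mathcal S$ is simply connected, it is a diffeomorphism. Hence $Y$ is contractible, and each $W\in\mathcal S$ contains $s(y)$ for exactly one $y$. Every positive line lies in some $W$, so $s$ is injective.
\end{proof}

\section{The period map and the kernel}
\label{sec:proofs}

\subsection{One-dimensional strata}
\label{sec:strata}

Let $\gamma$ be a multicurve with $m-1$ components. Its complement consists of pairs of pants and of one component $S$, which is a four-holed sphere or a one-holed torus. Holes may be marked points. The closure $\Tb_\gamma$ of $\T_\gamma$ is connected, and is obtained by adding the points $x_P$ for $P=\gamma\cup\{e\}$, where $e$ is a curve in $S$.

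The twists along $\gamma$ fix $\Tb_\gamma$ pointwise. At each point of $\Tb_\gamma$ they therefore preserve all the $E_k$, and so $E_k=\bigoplus_c(E_k\cap V_c)$. Thus each block $V_c$ carries a variation of Hodge structure over $\Tb_\gamma$. As a projective representation of the mapping class group of $S$, it is one of those of Lemma \ref{lem:small}.

When $S$ is a sphere, the quotient of $\Tb_\gamma$ by the pure mapping class group of $S$, with the coordinate $z$ at the points $x_P$, is a sphere $C$ with three cone points of order $5$. Its tangent bundle has degree $2-3\cdot\frac45=-\frac25$.

\begin{lemma}\label{lem:strata}
Let $V_c$ be a non-zero block for $\gamma$.
\begin{itemize}
\item[(i)] If $\dim V_c=1$, or if $S$ is a torus, there is $k$ such that $V_c\subset E_k(x)$ for all $x\in\Tb_\gamma$.
\item[(ii)] If $S$ is a sphere and $\dim V_c=2$, there is $k$ such that $V_c=\ell\oplus\ell'$ for line bundles $\ell\subset E_k$ and $\ell'\subset E_{k+1}$. The Kodaira-Spencer map $TC\to\Hom(\ell,\ell')$ is an isomorphism everywhere. At $x_{\gamma\cup\{e\}}$, the line $\ell$ is spanned by the basis vector in which $e$ has color $2$, and $\ell'$ by the one in which $e$ has color $0$.
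\item[(iii)] In case (ii), the Chern forms of the Hodge metrics of $\ell$ and $\ell'$ have integrals $\frac15$ and $-\frac15$ over $C$.
\end{itemize}
\end{lemma}

\begin{proof}
There is nothing to prove if $\dim V_c=1$. A block of dimension $2$ is irreducible by Lemma \ref{lem:small}. Either it lies in a single $E_k$, and $Q$ is definite on it, or it is a sum $\ell\oplus\ell'$ with $\ell\subset E_k$, $\ell'\subset E_{k'}$ and $k<k'$. In the second case $\ell$ is not constant, since it would otherwise be an invariant line. Hence $k'=k+1$, the Kodaira-Spencer map is not identically zero, and $Q$ is indefinite on $V_c$.

An invariant Hermitian form on an irreducible representation with finite projective image is definite. So Lemma \ref{lem:small} shows that we are in the first case for a torus and in the second case for a sphere. This proves (i) and the first assertion of (ii).

The line $\ell$ defines a non-constant equivariant holomorphic map to a hyperbolic disk in $\PP(V_c)$, and $\Hom(\ell,\ell')$ is the pull-back of the tangent bundle of that disk. It thus has negative degree on $C$. The Kodaira-Spencer map is then a non-zero section of a line bundle of degree less than $\frac25$. It cannot vanish at an ordinary point, and at a cone point its order of vanishing is some $j\in\{0,1\}$.

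At $x_{\gamma\cup\{e\}}$, the lines $\ell$ and $\ell'$ are the eigenlines of the twist along $e$. This twist acts by $\eta$ on the coordinate $z$, and by $\mu^{\pm1}=\eta^{\mp 1}$ on $\Hom(\ell,\ell')$. By equivariance the latter number equals $\eta^{j+1}$. Hence $j=0$, and the twist acts on $\Hom(\ell,\ell')$ by $\eta=\mu^{-1}$. So $\ell$ is the eigenline for $\mu$, and (ii) follows.

The Chern forms of $\ell$ and $\ell'$ are opposite, because $\det V_c$ is flat. Since $\Hom(\ell,\ell')\simeq TC$ has degree $-\frac25$, we get (iii).
\end{proof}

\subsection{The Hodge decomposition at a pants decomposition}
\label{sec:numbers}

For an admissible coloring $c$ of a pants decomposition, put
$$|c|=\#\{\text{edges colored }0\}-\#\{\text{vertices colored }(0,0,0)\}.$$
The ranks of the Hodge bundles were computed in \cite{God24}. We need their position with respect to the basis $(e_c)$, so we give a direct argument.

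\begin{proposition}\label{prop:degree}
After a shift of the index $k$, we have $e_c\in E_{|c|}(x_P)$ for every pants decomposition $P$ and every admissible coloring $c$ of $P$.
\end{proposition}

\begin{proof}
The vector $e_c$ spans a block for $P$, so it lies in $E_{k(P,c)}(x_P)$ for some integer $k(P,c)$. We must show that $k(P,c)-|c|$ is constant. Call $(P,c)$ and $(P',c')$ \emph{adjacent} if $P$ and $P'$ contain a common multicurve $\gamma$ with $m-1$ components on which $c$ and $c'$ agree. We allow $P=P'$.

We first check that $k(P,c)-|c|$ takes the same value on adjacent pairs. Only the edge $e$ and the vertices lying in $S$ can contribute differently to $|c|$ and $|c'|$. If $S$ is a torus, their total contribution is always $0$. If $S$ is a sphere with boundary colors $(0,0,0,0)$, $(2,2,0,0)$ or $(2,2,2,0)$, in any order, it is always $-1$, $0$ or $0$ respectively. In all these cases $k(P,c)$ is constant too, by Lemma \ref{lem:strata}(i). For a sphere with colors $(2,2,2,2)$, the contribution is $0$ if $e$ has color $2$ and $1$ if $e$ has color $0$. This agrees with Lemma \ref{lem:strata}(ii).

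It remains to connect all pairs by adjacencies. Any two pants decompositions are joined by a sequence of changes of a single curve \cite{HT80}. Hence all the pairs in which $c$ is constantly $2$ are connected. If $n=0$, so are the pairs in which $c$ is constantly $0$; choosing $P$ with a loop and recoloring that loop, we connect them to a pair where the color $2$ occurs.

Suppose now that both colors occur among the edges and legs. Since $G$ is connected, some vertex has colors $(0,2,2)$. Its edge $e$ of color $0$ is not a loop, so $e$ lies in a four-holed sphere. If the other endpoint of $e$ also has colors $(0,2,2)$, we recolor $e$ by $2$. Otherwise the sphere has boundary colors $(2,2,0,0)$. We then replace $e$ by a curve separating the two holes of color $2$, and this curve must have color $2$. In both cases we obtain an adjacent pair with fewer edges of color $0$, and we conclude by induction.
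\end{proof}

We keep this normalization from now on.

\begin{lemma}\label{lem:ranks}
We have $E_k=0$ unless $0\leq k\leq g-1+\lfloor n/2\rfloor$. The bundle $E_0$ has rank $1$, and $E_0(x_P)$ is spanned by the constant coloring $2$. The bundle $E_1$ has rank $m$, and $E_1(x_P)$ is spanned by the colorings whose set of edges of color $0$ is either
\begin{itemize}
\item[(a)] a single edge which is not a loop, or
\item[(b)] a loop together with its stem.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U$ be the set of vertices colored $(0,0,0)$ and $\partial U$ the set of edges with exactly one endpoint in $U$. Let $j$ be the number of edges of color $0$ with no endpoint in $U$. There are $\frac12(3\#U+\#\partial U)$ edges meeting $U$, so
$$|c|=\tfrac12(\#U+\#\partial U)+j.$$
Thus $|c|\geq0$, with equality only for the constant coloring $2$. We have $|c|=1$ exactly when $(\#U,\#\partial U,j)$ is $(0,0,1)$, $(1,1,0)$ or $(2,0,0)$. The first two cases are (a) and (b). The third forces $(g,n)=(2,0)$, which is excluded. There is one coloring of type (a) for each edge that is not a loop and one of type (b) for each loop, so there are $m$ in all.

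Let $H\subset G$ be the union of the closed edges and legs of color $2$. Then $|c|=\chi(H)-\chi(G)=\chi(H)+g-1$. A component of $H$ with positive Euler characteristic is a tree. It has at least two leaves, and these are ends of legs. Hence $\chi(H)\leq\lfloor n/2\rfloor$.
\end{proof}

For example, the ranks of $E_0,E_1,E_2$ are $1,6,8$ in type $(3,0)$ and $1,7,12$ in type $(3,1)$. This agrees with the signatures $(9,6)$ and $(13,7)$ listed, up to sign, in \cite{DM22}.

\subsection{Analysis of the Kodaira-Spencer map}
\label{sec:KS}

By Lemma \ref{lem:ranks}, the first Kodaira-Spencer map
$$\theta:T\RR\longrightarrow\Hom(E_0,E_1)$$
is a map between bundles of rank $m$. Its determinant is a holomorphic section of
$$\mathcal N=K_\RR\otimes\det\Hom(E_0,E_1).$$

\begin{lemma}\label{lem:nonzero}
The section $\det\theta$ is not identically zero.
\end{lemma}

\begin{proof}
Choose $P$ whose graph has no loop. Such a $P$ exists: replacing a stem by a curve which separates the two sides of its loop lowers the number of loops. The chart at $x_P$ has coordinates $(z_e)_{e\in P}$, and the $z_e$-axis comes from the stratum of $P\setminus\{e\}$. Apply Lemma \ref{lem:strata}(ii) to the block where $P\setminus\{e\}$ is colored by $2$. It shows that $\theta(\partial/\partial z_e)$ maps $E_0(x_P)$ onto the line spanned by the coloring in which only $e$ has color $0$. These $m$ lines are independent.
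\end{proof}

We identify the rational cohomology of $\RR$ with that of $\Mb$. Let $\lambda$ be the Hodge class, $\psi$ the sum of the cotangent classes at the marked points, and $\delta$ the class of the boundary of the stack $\Mb$. Let $\dell$ be the class of the divisor of curves with an elliptic tail in $\Mb$, so that $[\Delta]=\frac15\dell$. We have $K_{\Mb}=13\lambda+\psi-2\delta$ by \cite[Chapter XIII]{ACG11}. The Riemann-Hurwitz formula then gives
\begin{equation}\label{eq:canonical}
c_1(K_\RR)=13\lambda+\psi-\tfrac65\delta.
\end{equation}

\begin{proposition}\label{prop:class}
We have $c_1(\mathcal N)=\frac15\dell$ in $H^2(\Mb,\Q)$.
\end{proposition}

\begin{proof}
A class in $H^2(\Mb,\Q)$ is determined by its degrees on the one-dimensional strata. Indeed, by \cite[Section 2]{AC98}, the moduli spaces of stable curves have $H^1=0$, and restriction to the normalized boundary divisors is injective on $H^2$ in dimension at least $3$. In dimension $2$ the boundary curves span $H_2$. The claim follows by induction.

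So let $\gamma$ and $S$ be as in Section \ref{sec:strata}. We compute degrees along the corresponding gluing map from $\Mb_{1,1}$ or $\Mb_{0,4}$. The degree of $\Hom(E_0,E_1)$ is the integral of the Chern form of the Hodge metric over the open stratum. We use the standard formulas for the pull-backs of $\lambda$, $\psi$ and the boundary classes \cite[Chapter XVII]{ACG11}: each branch of a node on the moving component contributes minus the degree of its cotangent line.

\smallskip
\emph{Case 1: $S$ is a torus.} By Lemma \ref{lem:strata}(i), the Hodge decomposition is constant along the stratum, so $\Hom(E_0,E_1)$ has degree $0$. The degrees of the other classes are
$$\lambda=\tfrac1{24},\qquad\psi=0,\qquad\dell=-\tfrac1{24},\qquad\delta=\tfrac12-\tfrac1{24}.$$
By \eqref{eq:canonical}, $\mathcal N$ has degree $\frac{13}{24}-\frac65\cdot\frac{11}{24}=-\frac1{120}$, which is the degree of $\frac15\dell$.

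\smallskip
\emph{Case 2: $S$ is a sphere.} Let $k$ be the number of holes of $S$ which are not marked points. Let $a$ be the number of curves of $\gamma$ with both sides in $S$; we have $a\leq1$ since $(g,n)\neq(2,0)$. Let $b$ be the number of holes of $S$ which bound, on their other side, a one-holed torus without marked points. The degrees are
$$\lambda=0,\qquad\psi=4-k,\qquad\delta=3-k,\qquad\dell=a-b.$$
In the last formula, the term $a$ counts the boundary point of $\Mb_{0,4}$ at which two holes glued to each other come together and form an elliptic tail. By \eqref{eq:canonical}, $K_\RR$ has degree $\frac15(2+k)$.

Complete $\gamma$ to $P=\gamma\cup\{e\}$. If $a=1$, choose $e$ separating the two holes glued to each other, so that no loop of $G$ has its vertex in $S$. Along the stratum, $E_0$ is the line $\ell$ of the block where $\gamma$ is colored by $2$. The bundle $E_1$ is the holomorphic orthogonal sum of $m$ line bundles $L_c$, one for each coloring $c$ listed in Lemma \ref{lem:ranks}; here $L_c$ is the intersection of $E_1$ with the block containing $e_c$. Lemma \ref{lem:strata} gives the degree of $\Hom(E_0,L_c)$ as follows.
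\begin{itemize}
\item If only $e$ has color $0$, then $L_c$ is the line $\ell'$ of the block containing $E_0$. The degree is $-\frac25$.
\item If some hole of $S$ has color $0$, then the block has dimension $1$ and $L_c$ is flat. The degree is $-\frac15$. There are $k-a$ such colorings of type (a), one for each curve of $\gamma$ adjacent to $S$, and $b$ such colorings of type (b).
\item In all other cases, $e$ and the four holes have color $2$. Then $L_c$ is the line $\ell$ of a block of dimension $2$, and the degree is $0$.
\end{itemize}
Hence $\Hom(E_0,E_1)$ has degree $-\frac15(2+k-a+b)$. So $\mathcal N$ has degree $\frac15(a-b)$, which is again the degree of $\frac15\dell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:immersion}]
By Lemma \ref{lem:nonzero} and Proposition \ref{prop:class}, the zeros of $\det\theta$ form an effective divisor $Z$ on $\RR$ of class $\frac15\dell=[\Delta]$. If $g\geq1$, then $\Delta$ is covered by the curves along which an elliptic tail varies and the rest of the stable curve is fixed. These are homologous to the curves of Case 1 above, so $Z$ has negative degree on them and must contain them. Thus $Z-\Delta$ is effective, and this is also true if $g=0$. Its class is zero and the space underlying $\Mb$ is projective, so $Z=\Delta$.

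By Lemma \ref{lem:extension}, the map $\theta$ is also defined on $\X$. We have just seen that its determinant does not vanish on $\RR\setminus\Delta$, whose complement in $\X$ has codimension at least $2$. The charts of $\X$ are smooth, and the zero set of a holomorphic function is empty or of pure codimension $1$. So $\theta$ is an isomorphism at every point of $\X$.

Define $s:\Xt\to\PP(V)$ by $s(x)=E_0(x)$. Its differential is $\theta$, so $s$ is an immersion in every orbifold chart. The isotropy groups of $\Xt$ act effectively on the charts and leave $s$ invariant. As an immersion is locally injective, these groups are trivial, and $\Xt$ is a manifold.
\end{proof}

\subsection{Analysis of $\Ker\rho_5$}
\label{sec:kernel}

\begin{proposition}\label{prop:injective}
If $2g+n\leq7$, then $s:\Xt\to\PP(V)$ is injective and $\Xt$ is contractible.
\end{proposition}

\begin{proof}
We have $g-1+\lfloor n/2\rfloor\leq2$, so $V=E_0\oplus E_1\oplus E_2$ by Lemma \ref{lem:ranks}. The form $Q$ is positive on $E_0\oplus E_2$ and negative on $E_1$. Its signature is therefore $(\dim V-m,m)$, where $m=\dim\Xt$.

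The values of $s$ are positive lines. By Theorem \ref{thm:immersion}, its differential is injective with image $\Hom(E_0,E_1)$. Hence the form of Section \ref{sec:spacelike} pulls back to a positive definite metric on $\Xt$. This metric is invariant under the cocompact action of $\pi_1(\X)$, so it is complete. Proposition \ref{prop:spacelike} applies.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:genus3} and \ref{thm:marked}]
Theorem \ref{thm:genus3} is the case $(g,n)=(3,0)$ of Theorem \ref{thm:marked}. Let $f\in\Ker\rho$. It acts on $\Xt$ through $\pi_1(\X)=\Mod_{g,n}/N$, and $s\circ f=s$ by equivariance. By Proposition \ref{prop:injective}, $f$ acts trivially on $\Xt$. The generic isotropy group of $\X$ is trivial, so $\pi_1(\X)$ acts faithfully, and $f\in N$. We conclude that
$$\Ker\rho\subset N\subset T_5\subset\Ker\rho.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:support}]
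Suppose that $f\in\Ker\rho_5$ is supported on a subsurface $S$ as in the statement. By Theorem \ref{thm:genus3}, we may assume that $S$ has boundary. If $S$ is an annulus, a pair of pants or a one-holed torus, we enlarge it to a connected essential subsurface of Euler characteristic $-2$. Then $S$ has genus $h$ and $n$ boundary components, with $(h,n)$ regular and $2h+n\leq7$.

The block of $V_{g,0}$ in which $\partial S$ is colored by $2$ is $V_{h,n}\otimes V'$. Here $V'\neq0$, because the constant coloring $2$ is always admissible. The class $f$ acts on the first factor only, so its image in $\Mod_{h,n}$ lies in $\Ker\rho_{h,n}=T_5$. Hence $f=ut$, where $u\in T_5$ and $t$ is a product of twists along $\partial S$. In particular $t\in\Ker\rho_5$.

Write $t=\prod_{e\in P}t_e^{n_e}$ for a pants decomposition $P$ of $\Sigma$, where $t_e$ is the twist along $e$. Its eigenvalue on the constant coloring $2$ must equal its eigenvalue on each coloring of Lemma \ref{lem:ranks}. Type (a) gives $5\mid n_e$ when $e$ is not a loop. Type (b) then gives $5\mid n_e$ when $e$ is a loop. So $t\in T_5$, and $f\in T_5$.
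\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:thin}]
By Theorem \ref{thm:genus3}, the group $\Gamma=\Mod(\Sigma)/T_5$ embeds in $\mathrm{PGL}_{15}(\C)$. Being finitely generated, it has a torsion-free subgroup of finite index. This subgroup acts freely and cocompactly on $\Xt$, which is a contractible complex manifold of dimension $6$. In particular $\Gamma$ has virtual cohomological dimension $12$.

Let $\Lambda$ be the group of projective transformations preserving the Hermitian form of the TQFT and the lattice of \cite{GM07}. The form is definite at one real place of $\Q(\sqrt5)$ and has signature $(9,6)$ at the other \cite{DM22}. So $\Lambda$ is a cocompact arithmetic lattice in $\mathrm{PU}(9,6)$, of virtual cohomological dimension $2\cdot9\cdot6=108$. Hence $\rho_5(\Mod(\Sigma))\simeq\Gamma$ has infinite index in $\Lambda$. It is Zariski dense by the theorem of Larsen and Wang \cite{LW05}, which says that it is dense in the projective unitary group at the definite place.
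\end{proof}

\section{Further comments}
\label{sec:comments}

The types $(2,1)$ and $(3,1)$ of Theorem \ref{thm:marked} describe the kernel of the level $5$ quantum representations of the surface groups of genus $2$ and $3$, obtained by restriction to the point pushing subgroup. It is the intersection of that subgroup with $T_5$. The kernel modulo $1-\zeta_p$ of these representations was computed in \cite{DS23}.

In the proof of Theorem \ref{thm:marked}, the hypothesis $2g+n\leq7$ serves only to ensure that $E_1$ is a maximal negative subspace. For the closed surface of genus $4$, the Hodge bundles have ranks $1,9,24,16$ by the formula of \cite{God24}. The map $s$ is still a complete spacelike immersion, but the negative index of $Q$ is $25$ while $\dim\X=9$. The projection $I\to\mathcal S$ of Proposition \ref{prop:spacelike} is then an immersion of positive codimension rather than a covering. We do not know whether $s$ is injective for $g\geq4$. If it were, the proof of Theorem \ref{thm:marked} would answer Question \ref{q:kernel} at level $5$ in every genus.

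\end{document}
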